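\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathptmx}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\widehat{\mathcal{O}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sz}[1]{[\![#1]\!]}

\title[Ratios and zeros of $L$-functions for $\GL_r$]
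{Poincar\'e series, ratios of $L$-functions,\\ and correlations of zeros\\
for the general linear groups $\GL_r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the cusp forms of prime conductor on $\GL_r$ over $\mathbb{F}_q(t)$ we
determine harmonic averages of ratios of standard $L$-functions as the
conductor grows. Both $q$ and $r\ge2$ are fixed and arbitrary. The formula
predicted by the ratios conjecture is proved, with a power saving, for up to
$4r-2$ values on the critical line in the numerator and any number of values
at a fixed distance from that line in the denominator. The correlations of
all orders of the zeros are shown to be those of the unitary group for test
functions with Fourier support in $\sum|\xi_i|<2r$.

Earlier results with an arbitrarily large range require the field of
constants to be large. The present ones hold over every $\mathbb{F}_q(t)$,
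and they give the full sine process when $r$ tends to infinity slowly. No
Kloosterman sum is estimated. Instead, the off-diagonal terms on $\GL_r$ are
majorized by a count of lattice vectors, which is expressed through the
spectrum of $\GL_{r-1}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Theta$ be drawn from the unitary group $\U_N$ with Haar measure. The
average of a product of ratios of characteristic polynomials of $\Theta$ was
computed for all $N$ by Conrey, Farmer and Zirnbauer \cite{CFZ1}. Their main
motivation came from number theory. In \cite{CFZ2} they conjectured that the
same formula, corrected by an Euler product, gives the average of ratios of
$L$-functions over a family of unitary type. This \emph{ratios conjecture}
contains the moment conjecture of \cite{CFKRS} and predicts all correlations
of the zeros.

Progress on these predictions is measured by the length of the Dirichlet
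polynomials whose mean square can be found. Orthogonality of the coefficients
reaches a length equal to the conductor. For the zeros this gives test
functions with Fourier support in $\sum|\xi_i|<2$, the range of Montgomery
\cite{Mo} and of Rudnick and Sarnak \cite{RS}. Over the rational numbers the
length has been pushed to the square of the conductor in a few families. Over
function fields one can go arbitrarily far, but so far only by enlarging the
field of constants.

We show here that the \emph{rank} of the group can take over the role of the
size of the field. For cusp forms on $\GL_r$ we reach the $r$-th power of the
conductor, over any field of constants.

\subsection{Statement of results}

Let $F=\mathbb{F}_q(t)$, with ring of adeles $\A$, and fix $r\ge2$. Let $Q$
be a place of $F$ of degree $M>2r$, and put $N=M-2r$. Our family consists of
the unitary cuspidal automorphic representations $\pi$ of $\GL_r(\A)$ of
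conductor $Q$, with arbitrary central character. By the work of Lafforgue
\cite{La}, the standard $L$-function of $\pi$, with all places included, is
\[
   L(s,\pi)=\Det(1-u\,\Theta_\pi),\qquad u=q^{1/2-s},
\]
for a conjugacy class $\Theta_\pi$ in $\U_N$.

Twisting $\pi$ by $|\det|^{\mathrm{i}\tau}$ multiplies $\Theta_\pi$ by a
scalar. Fix an idele $a$ of degree one. Every member of the family is a twist
of one whose central character is trivial on $a$, and there are finitely many
of the latter. Give each of them the harmonic weight $\mathrm{wt}(\pi)$, the
squared modulus of the first Whittaker coefficient of its $L^2$-normalized
newform. (Up to a common constant and a factor $1+O(q^{-M})$, this is
$1/L(1,\pi,\mathrm{Ad})$.) For a class function $f$ on $\U_N$ put
\[
  \E_Q f=\sum_\pi \mathrm{wt}(\pi)\int_0^1
  f(\mathrm{e}^{2\pi\mathrm{i}\theta}\Theta_\pi)\,d\theta\ \Big/\
  \sum_\pi \mathrm{wt}(\pi).
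\]
The denominator will be seen to be positive for large $M$. The quantity to be
averaged is
\begin{equation}\label{eq:Z}
  Z(\Theta)=\frac{\prod_{i=1}^{n}\Det(1-x_i\Theta)\,\Det(1-x_i'\bar\Theta)}
  {\prod_{i=1}^{n'}\Det(1-y_i\Theta)\,\Det(1-y_i'\bar\Theta)} .
\end{equation}

To write down the prediction, put $q_v=q^{\deg v}$ for a place $v$, and
\[
   L_v(u,X)=\Det\big(1-(q^{-1/2}u)^{\deg v}X\big)^{-1}.
\]
Let $Z_v(X)$ be obtained from \eqref{eq:Z} on replacing $\Det(1-u\Theta)$ by
$L_v(u,X)$ and $\Det(1-u\bar\Theta)$ by $L_v(u,\bar X)$. The \emph{diagonal
series} is
\begin{equation}\label{eq:diag}
  \mathcal{D}(x,y;x',y')=\prod_v\int_{\U_r}Z_v(X)\,dX=Y\cdot A,\qquad
  Y=\frac{\prod(1-x_iy_l')\prod(1-y_ix_l')}{\prod(1-x_ix_l')\prod(1-y_iy_l')} .
\end{equation}
The arithmetic factor $A$ is holomorphic on the closed polydisc of radius
$q^{1/4}$ (Lem.\ \ref{lem:A}). With
$z=(x_1,\dots,x_n,1/x_1',\dots,1/x_n')$, the recipe of \cite{CFZ2} gives
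\begin{equation}\label{eq:recipe}
  \mathcal{R}_N=\sum_{[w]\in \mathrm{S}_{2n}/(\mathrm{S}_n\times \mathrm{S}_n)}\
  \prod_{l>n}\Big(\frac{z_{w(l)}}{z_l}\Big)^{N}\,
  \mathcal{D}\big(z_{w(1)},\dots,z_{w(n)},y;\,
  z_{w(n+1)}^{-1},\dots,z_{w(2n)}^{-1},y'\big).
\end{equation}
The poles at $z_i=z_l$ cancel in the sum. With $A$ replaced by $1$, this is
the formula of \cite{CFZ1} for $\U_N$.

\begin{thm}\label{thm:ratios}
Let $q$ be any prime power, $0\le n<2r$, $n'\ge0$, and $0<\eta\le1/(4r)$. Put
$c=\min\{\eta(2r-n),\tfrac14\}$. For every $\eps>0$,
\[
   \E_Q Z=\mathcal{R}_N+O\big(q^{-(c-\eps)N}\big),
\]
uniformly for $|x_i|=|x_i'|=1$ and $|y_i|,|y_i'|\le q^{-\eta}$.
\end{thm}

Implied constants may always depend on $q$, $r$, $\eps$ and the other fixed
parameters, but never on $Q$. The case $n'=0$, $\eta=1/(4r)$ reads as follows.

\begin{cor}\label{cor:moments}
In this family the conjecture of \cite{CFKRS} holds, with a power saving, for
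all even shifted moments up to and including the $(4r-2)$-th.
\end{cor}

Now write the eigenvalues of $\Theta$ as
$\mathrm{e}^{2\pi\mathrm{i}\gamma_j/N}$ and extend the $\gamma_j$ with period
$N$. These are the ordinates of the zeros, scaled to unit mean spacing. For a
Schwartz function $\varphi$ on $\mathbb{R}^n$ set
\[
  C_\varphi(\Theta)=\frac1N\int_0^N\sum_{j_1,\dots,j_n\ \mathrm{distinct}}
  \varphi(\gamma_{j_1}-\tau,\dots,\gamma_{j_n}-\tau)\,d\tau ,
\]
\[
  C_\varphi^{\infty}=\int_{\mathbb{R}^n}\varphi(\gamma)\,
  \Det\Big(\frac{\sin\pi(\gamma_i-\gamma_l)}{\pi(\gamma_i-\gamma_l)}\Big)\,d\gamma .
\]
We use the convention $\widehat\varphi(\xi)=\int\varphi(\gamma)\,
\mathrm{e}^{-2\pi\mathrm{i}\gamma\cdot\xi}d\gamma$.

\begin{thm}\label{thm:zeros}
Let $q$ be any prime power and $n\ge1$. If $\widehat\varphi$ is supported in
the region $\sum|\xi_i|<2r$, then $\E_Q\,C_\varphi\to C^\infty_\varphi$ as
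$M\to\infty$. If it is supported in $\sum|\xi_i|<r$, then moreover
$\E_Q\,|C_\varphi-C^\infty_\varphi|^2\to0$.
\end{thm}

In particular, Montgomery's form factor equals $\min(|\alpha|,1)$, in the weak
sense, for $|\alpha|<r$. The second assertion is a statement about almost
every individual $L$-function of the family.

\begin{cor}\label{cor:sine}
\emph{(a)} The mean proportion of simple zeros is at least
$1-1/(3r^2)-o(1)$.

\emph{(b)} For every $q$ there is a function $r_0(M)\to\infty$ with the
following property. If $r\to\infty$ and $r\le r_0(M)$, the point process
$(\gamma_j)$ under $\E_Q$ converges in law to the sine process.
\end{cor}

\subsubsection{Other approaches}

The closest earlier results concern holomorphic forms on $\Gamma_1(Q)$ over
$\mathbb{Q}$, which correspond to $r=2$. Iwaniec and Li \cite{IL} found that
the orthogonality of Hecke eigenvalues in that family fails in a structured
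way beyond the conductor. Chandee and Li \cite{CLi} evaluated the sixth
moment. Chandee, Klinger-Logan and Li \cite{CKL} obtained the pair
correlation for $|\alpha|<2$ under the Riemann hypothesis. The same ranges are
reached for Dirichlet characters, after averaging over the modulus, by the
asymptotic large sieve \cite{CIS,CLLR,CLe}. They agree with our ranges for
$r=2$. In higher rank, Blomer's analysis of the Kuznetsov formula \cite{Bl}
gives upper bounds for Hecke eigenvalues of index up to the square of the
level.

Over function fields, Katz and Sarnak \cite{KS} let $q\to\infty$ first. For
quadratic characters and fixed $q$, homological stability \cite{BDPW,MPPR}
gives the moments, and Wang \cite{Wa} deduced ratios and one-level densities.
There $q$ must be large in terms of the moment or of the support. Sawin
\cite{Sa} reduced the moments of a unitary family to a hypothesis on
cohomology, again useful for large $q$.

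Three ideas are borrowed. Sorting exponents with a Vandermonde determinant
comes from \cite{Sa}; the underlying expansion in Schur functions appears in
\cite{BG}. Positivity in a Rankin--Selberg unfolding underlies the large
sieves of \cite{DK,TZ}. And our passage from $\GL_r$ to $\GL_{r-1}$ is a
relative of the switch to the complementary divisor in \cite{CIS}.

\subsubsection{What remains open}

For fixed $r$ we do not reach the $4r$-th moment, nor test functions of
unrestricted support, nor denominators at distance $O(1/N)$ from the critical
line. The averages carry harmonic weights. From geometry we take only the
Ramanujan bound and the Riemann hypothesis, so one may hope for a conditional
version over $\mathbb{Q}$. The archimedean place is not treated here, and no
such version is claimed.

\subsection{Some definitions concerning symmetric functions}

Let $\Lambda$ be the ring of symmetric functions, with the usual elements
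$e_i$, $\mathsf{h}_i$, $p_i$, $s_\kappa$ and Littlewood--Richardson
coefficients $c^\kappa_{\nu\zeta}$; see \cite{Mac}. A partition $\kappa$ has
size $|\kappa|$, transpose $\kappa^T$ and $\ell(\kappa)$ rows. Its
\emph{depth} is the number of boxes on its diagonal. A power series $L(u)$
with $L(0)=1$ defines a specialization $f\mapsto f[L]$ of $\Lambda$ by
$\sum(-1)^ie_i[L]\,u^i=L(u)$. Thus $f(\Theta)=f[\Det(1-u\Theta)]$, and
\begin{equation}\label{eq:LR}
   s_\kappa[L_1L_2]=\sum_{\nu,\zeta}c^\kappa_{\nu\zeta}\,s_\nu[L_1]\,s_\zeta[L_2].
\end{equation}

For $1\le j\le r$, attach to each place $v$ a family $X_v$ of $j$ variables.
Let $H_j$ be the algebra of polynomials that are symmetric in each family.
Its elements are finite sums
\[
   \alpha=\sum_\lambda\alpha_\lambda\prod_v s_{\lambda_v}(X_v),
\]
where each $\lambda_v=(\lambda_{v,1}\ge\dots\ge\lambda_{v,j}\ge0)$ is a
partition and almost all are empty. We grade $H_j$ by
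$\deg\lambda=\sum_v|\lambda_v|\deg v$, and put
$\langle\alpha,\beta\rangle=\sum\alpha_\lambda\bar\beta_\lambda$ and
$\|\alpha\|^2=\langle\alpha,\alpha\rangle$. This is the inner product defined
by independent Haar matrices $X_v\in\U_j$. Every $f\in\Lambda$ gives an
element of the same degree,
\[
   f^{(j)}=f\Big[\prod\nolimits_vL_v(u,X_v)\Big]\in H_j .
\]

\subsection{The averages behind both theorems}

Both theorems will be deduced from the following statement.

\begin{prop}\label{prop:main}
Fix $d$. Let $\kappa,\kappa'$ be partitions of depth at most $d$ and of the
same size $m\le rN$, with $\ell(\kappa)+\ell(\kappa')\le N+d$. Then
\[
  \E_Q\,s_\kappa(\Theta)\,\overline{s_{\kappa'}(\Theta)}
  =\big\langle s_\kappa^{(r)},s_{\kappa'}^{(r)}\big\rangle
  +O\big(q^{-\frac12(N-m/r)+\eps N}\big).
\]
\end{prop}

\begin{rem}
For partitions of different sizes both the average and the inner product
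vanish. Some condition on the rows is needed, since $s_\kappa(\Theta)=0$ when
$\ell(\kappa)>N$. The condition imposed here costs nothing: the irreducible
characters of $\U_N$ are indexed by the pairs of partitions with at most $N$
rows in total.
\end{rem}

\subsection{Plan of the proof}

The average in Prop.\ \ref{prop:main} is essentially an inner product of two
Poincar\'e series. Its off-diagonal part comes from pairs of distinct vectors
in a lattice that are congruent modulo $Q$. We majorize it by a positive
quantity $T_r(\alpha,M)$, in which one counts the lattice vectors divisible by
a modulus of degree $M$. The argument then rests on three facts.
\begin{itemize}
\item[A.] The count decays exponentially with the degree:
$T_r(\alpha,M)\le q^{b-M}T_r(\alpha,b)$ for $b\le M$. So a crude bound at a
smaller modulus gives a power saving at the true one.
\item[B.] By Poisson summation, $T_j(\alpha,b)$ is expressed through
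$q^{-b}T_{j-1}$ and through mean squares over the \emph{whole} spectrum of
$\GL_{j-1}$, at levels of degree about $b$.
\item[C.] On that spectrum the Riemann hypothesis gives $s_\kappa$ a bound of
Lindel\"of quality, except where the $L$-function has poles. Each pole costs
$q^{\ell(\kappa)}$ in the mean square, and each pole makes the spectral mass
smaller by $q^{-b}$.
\end{itemize}
Together, B and C give $T_r(s_\kappa^{(r)},b)\ll q^{\eps N}$ for
$b\ge\max\{\ell(\kappa),m/r\}$, and A converts this into the required saving.

Sect.\ \ref{sect:schur} contains the estimates for Schur functions and Sect.\
\ref{sect:background} the automorphic background. The theorems are proved in
Sect.\ \ref{sect:averages}, granting the bound for $T_j$, which is established
in Sect.\ \ref{sect:key}.

\section{Schur functions of Euler products}\label{sect:schur}

\subsection{Partitions of bounded depth}

\begin{lem}\label{lem:schur}
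Fix $d$, and let $\kappa$ have size $m$ and depth $d'\le d$.

\emph{(a)} The number of such partitions, and the sum
$\sum_{\nu,\zeta}c^\kappa_{\nu\zeta}$, are bounded by a polynomial in $m$.

\emph{(b)} If $\kappa=(a_1,\dots,a_{d'}\,|\,b_1,\dots,b_{d'})$ in Frobenius
notation, then $(-1)^{\sum b_i}s_\kappa[L]$ is the coefficient of
$\prod x_i^{b_i}y_i^{a_i}$ in
\begin{equation}\label{eq:giambelli}
   \Det\Big(\frac1{y_l-x_i}\Big)\prod_{i=1}^{d'}\frac{L(x_i)}{L(y_i)} ,
\end{equation}
expanded in the region $|x_i|<|y_l|$.
\end{lem}

\begin{proof}
(a) A partition of depth at most $d$ is determined by its first $d$ rows and
columns. The number of semistandard supertableaux of shape $\kappa$ on $2d$
even and $2d$ odd letters is therefore polynomially bounded, such a tableau
being a chain of $4d$ subpartitions. Split the letters into two sets of $d$
even and $d$ odd ones. By \eqref{eq:LR} that number is at least
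$\sum c^\kappa_{\nu\zeta}$, because every shape of depth at most $d$ carries a
tableau on such a set.

(b) By \cite[I.3, Ex.\ 9 and 14]{Mac} we have
\[
  \frac{L(x)}{(y-x)L(y)}=\frac1{y-x}+\sum_{a,b\ge0}(-1)^bs_{(a|b)}[L]\,x^by^a ,
  \qquad s_\kappa=\Det\big(s_{(a_l|b_i)}\big).
\]
The expression \eqref{eq:giambelli} is the determinant of the left side at the
points $(x_i,y_l)$. The terms $1/(y_l-x_i)$ contribute only negative powers of
$y_l$.
\end{proof}

Integrating over $|x_i|=\rho^2$, $|y_i|=\rho$ with a fixed $\rho<1$, we obtain
\begin{equation}\label{eq:cauchy}
   |s_\kappa[L]|\ll \mathrm{e}^{2dB}\rho^{-2|\kappa|}
   \qquad\text{if }|\log L(u)|\le B\text{ for }|u|\le\rho .
\end{equation}

\subsection{The Riemann hypothesis}

Let $\mathcal{G}_j$ be the set of representations
$\pi=\pi_1\boxplus\dots\boxplus\pi_s$ of $\GL_j(\A)$ unitarily induced from
unitary cuspidal representations. Write $c(\pi)$ for the degree of the
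conductor, and $k(\pi)$ for the number of the $\pi_i$ that are everywhere
unramified characters of $\GL_1$. Let $X_v(\pi)$ be the family of inverse
roots of the local $L$-factor, completed by zeros when necessary.

We use the following consequences of \cite{La} and of Deligne's theorem. All
entries of $X_v(\pi)$ have modulus at most one. With $k=k(\pi)$,
\begin{equation}\label{eq:RH}
  \prod_vL_v(u,X_v(\pi))=\frac{P(u)}{\prod_{a=1}^k(1-\omega_au)(1-\omega_au/q)},
  \qquad|\omega_a|=q^{1/2},
\end{equation}
where the polynomial $P$ has degree at most $c(\pi)$ and all its roots on the
unit circle. Finally, since $F$ has genus zero, an everywhere unramified
cuspidal representation is a character of $\GL_1$.

For a finite set $S$ of places put $\deg S=\sum_{v\in S}\deg v$.

\begin{lem}\label{lem:lindelof}
Fix $\rho<1$ and $\eps>0$. Let $\pi\in\mathcal{G}_j$, $0\le j\le r$, be
unramified outside $S$. For $v\in S$ let $Y_v$ be any family of at most $r$
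numbers of modulus at most $q_v^{1/2}$, and put
\[
  L(u)=\prod_{v\in S}L_v(u,Y_v)\prod_{v\notin S}L_v(u,X_v(\pi)),\qquad
  L_0(u)=L(u)\prod_{a=1}^{k(\pi)}(1-\omega_au).
\]
Then $|\log L_0(u)|\le\eps(\deg S+c(\pi))+O(1)$ for $|u|\le\rho$.
\end{lem}

\begin{proof}
Write $\log L_0=\sum c_iu^i/i$. The Euler product gives $c_i\ll q^i$, while
\eqref{eq:RH} gives $c_i\ll1+\deg S+c(\pi)$. Use the first bound for
$i\le i_0$ and the second for $i>i_0$, with $i_0$ large in terms of $\rho$
and $\eps$.
\end{proof}

The same splitting of the places by degree shows that, for fixed $C$ and
$\rho<1$,
\begin{equation}\label{eq:divisor}
   C^{\#S}\prod_{v\in S}(1-\rho^{\deg v})^{-C}\ll q^{\eps\deg S}.
\end{equation}

\subsection{A measure of size}

The induction in Sect.\ \ref{sect:key} modifies $s_\kappa^{(j)}$ at a few
places. We therefore need a norm that tolerates such changes. For
$\alpha\in H_j$ write $\lambda_S=(\lambda_v)_{v\in S}$ and expand
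$\alpha=\sum\alpha_{\lambda_S}\prod_{v\in S}s_{\lambda_v}(X_v)$, with
$\alpha_{\lambda_S}$ a polynomial in the remaining variables. Put
\[
  \|\alpha\|_S^2=\sum_\lambda q^{\deg\lambda_S}|\alpha_\lambda|^2,\qquad
  \|\alpha\|_{S,\pi}^2=\sum_{\lambda_S}q^{\deg\lambda_S}
  \big|\alpha_{\lambda_S}(\pi)\big|^2 .
\]
Here $\pi\in\mathcal{G}_{j'}$, with $0\le j'\le j$, is unramified outside $S$,
and we evaluate at the $X_v(\pi)$ completed by zeros. Both expressions are
mean squares in which $X_v$ is Haar distributed on $q_v^{1/2}\U_j$ for
$v\in S$.

\begin{defn}
Given $\ell\ge0$, $\eps>0$ and a finite set $S_0$, let $\sz{\alpha}_{S_0}$ be
the least constant such that, for all finite $S\supset S_0$ and all $\pi$ as
above,
\[
  \|\alpha\|_S\le\sz{\alpha}_{S_0}\,q^{\eps\deg S},\qquad
  \|\alpha\|_{S,\pi}\le\sz{\alpha}_{S_0}\,
  q^{\eps(\deg S+c(\pi))+k(\pi)\ell/2}.
\]
\end{defn}

\begin{lem}\label{lem:size}
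If $\kappa$ has depth at most $d$ and at most $\ell$ rows, then
$\sz{s_\kappa^{(j)}}_\emptyset\ll q^{\eps|\kappa|}$.
\end{lem}

\begin{proof}
To bound $\|\cdot\|_{S,\pi}$ it suffices to bound $s_\kappa[L]$ for $L$ as in
Lem.\ \ref{lem:lindelof}. Apply \eqref{eq:LR} to the factors
$\prod(1-\omega_au)^{-1}$ and $L_0$. The value of $s_\nu$ on the first factor
is $(-1)^{|\nu|}s_{\nu^T}(\omega_1,\dots,\omega_k)$, which vanishes unless
$\nu$ has at most $k$ columns. As $\nu\subset\kappa$, this forces
$|\nu|\le k\ell$. The value is then at most $q^{k\ell/2}$ times a polynomial
in $|\kappa|$. The values $s_\zeta[L_0]$ are bounded by \eqref{eq:cauchy} and
Lem.\ \ref{lem:lindelof}, with $\rho$ close to $1$, and Lem.\
\ref{lem:schur}(a) controls the number of terms.

For $\|\cdot\|_S$, apply Minkowski's inequality in Cauchy's formula for the
coefficient of \eqref{eq:giambelli}; only finitely many places matter. The
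mean square of $\prod L(x_i)/L(y_i)$ is an Euler product. Its factor at
$v\notin S$ is $1+O(q_v^{-1}\rho^{2\deg v})$, because
$\int_{\U_j}\mathrm{Tr}\,X\,dX=0$. These factors have a bounded product, and
those at $v\in S$ are covered by \eqref{eq:divisor}.
\end{proof}

Three operations on $\alpha\in H_j$ will be used. Here $D=\sum D_v\,v$ and
$\cc$ are effective divisors.
\begin{itemize}
\item $\alpha_D\in H_{j-1}$: keep the terms with $\lambda_{v,j}=D_v$ for all
$v$, subtract $D_v$ from each part of $\lambda_v$, and drop the last part.
\item $\alpha^D\in H_j$, for $D$ supported on $\cc$: keep the terms with
$\lambda_{v,j}=D_v$ for $v\mid\cc$, and subtract $D_v$ from each part of
those $\lambda_v$.
\item $\alpha^\flat\in H_j$: keep the terms with $\lambda_v=\emptyset$ for
$v\mid\cc$. This deletes the Euler factors at $\cc$.
\end{itemize}
The first two lower the degree by $j\deg D$. At a place of $S$, each operation
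selects a subset of the terms in $\|\cdot\|_S$ and $\|\cdot\|_{S,\pi}$.
Outside $S\supset\supp D$, the first one sets the last variable to zero.
Hence
\begin{equation}\label{eq:operations}
\begin{gathered}
  \sz{\alpha_D}_{S_0\cup\supp D}\le q^{-j\deg D/2}\sz{\alpha}_{S_0},\qquad
  \sz{\alpha^D}_{S_0\cup\supp\cc}\le q^{-j\deg D/2}\sz{\alpha}_{S_0},\\
  \sz{\alpha^\flat}_{S_0\cup\supp\cc}\le\sz{\alpha}_{S_0}.
\end{gathered}
\end{equation}

\subsection{The arithmetic factor}

\begin{lem}\label{lem:A}
The function $A$ of \eqref{eq:diag} is holomorphic near the closed polydisc of
radius $q^{1/4}$, for any numbers of variables $x,y,x',y'$.
\end{lem}

\begin{proof}
Let $Y_v$ be $Y$ with each variable $u$ replaced by $(q^{-1/2}u)^{\deg v}$. By
Cauchy's identity $Y_v$ is a sum, over all partitions $\lambda$, of terms of
degree $2|\lambda|$ in these local variables. By Schur orthogonality
$\int Z_v\,dX$ is the same sum restricted to $\ell(\lambda)\le r$. On a
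polydisc of radius $R<q^{1/2}$ the quotient of the two is therefore
$1+O((q^{-1}R^2)^{(r+1)\deg v})$. As $r\ge2$, the product of these quotients
converges for $R<q^{1/3}$. Finally
$\prod_v(1-(u/q)^{\deg v})^{-1}=(1-u)^{-1}(1-u/q)^{-1}$. So $\prod Y_v$ is $Y$
times the value of $Y$ at the variables divided by $q^{1/2}$.
\end{proof}

\section{Background material on Poincar\'e series}\label{sect:background}

\subsection{Whittaker functions}

Let $\OO$ be the ring of integral adeles. We use the same letter for a divisor
and for an idele representing it. Fix a non-trivial character $\psi$ of
$F\backslash\A$ and give $F\backslash\A$ volume one. Then $\OO$ has volume
$q$, and its annihilator under $\psi$ is $\dd\OO$ with $\deg\dd=2$.

In $G=\GL_j$ let $V$ be the upper unitriangular group, on which $\psi$ is
evaluated at the sum of the superdiagonal entries. Let $P$ be the stabilizer
of the row vector $\ee=(0,\dots,0,1)$, and put $K=G(\OO)$ and
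$\mathbf{t}=\mathrm{diag}(\dd^{j-1},\dots,\dd,1)$. Let $\varpi^\lambda$ be the
diagonal adele with valuations $\lambda_{v,1},\dots,\lambda_{v,j}$ at $v$, and
$\delta$ the modulus character of the Borel subgroup.

For $\alpha\in H_j$ define $W_\alpha$ on $G(\A)$ by
\[
   W_\alpha(n\,\mathbf{t}\,\varpi^\lambda k)=\psi(n)\,\delta^{1/2}(\varpi^\lambda)\,
   \alpha_\lambda\qquad(n\in V(\A),\ k\in K),
\]
and by zero off these double cosets. The definition is consistent because the
$\lambda_v$ are dominant. For $\uu=\ee\gamma\in F^j\setminus\{0\}$, with
$\gamma\in G(F)$, put
\[
   f_\alpha(\uu,h)=\sum_{\gamma'\in V(F)\backslash P(F)}W_\alpha(\gamma'\gamma h).
\]
This vanishes unless $\uu h\in\OO^j$. All sums below are locally finite and
all integrands have compact support, since $W_\alpha$ has compact support
modulo $V(F)$.

The $\psi$-Whittaker coefficient of $f_\beta(\ee,\cdot)$ is $W_\beta$, as in
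the Fourier expansion of cusp forms \cite{Sha}. Write
$[G]=G(F)\backslash G(\A)$. Unfolding shows that the Haar measure can be
normalized so that
\begin{equation}\label{eq:isometry}
   \int_{[G]}\sum_{\uu\ne0}f_\alpha(\uu,h)\,\overline{f_\beta(\uu,h)}\,dh
   =\int_{V(F)\backslash G(\A)}W_\alpha\overline{W_\beta}\,dh
   =\langle\alpha,\beta\rangle .
\end{equation}

\subsection{Two quadratic forms}

For an effective divisor $\cc$ put
\[
  \QQ_j(\alpha,\beta;\cc)=\int_{[G]}\ \sum_{(\uu-\uu')h\in\cc\OO^j}
  f_\alpha(\uu,h)\,\overline{f_\beta(\uu',h)}\,dh ,
\]
and write $\QQ_j(\alpha;\cc)$ when $\beta=\alpha$. Grouping the vectors
$\uu h$ by their class modulo $\cc$ shows that this form is positive
semi-definite.

For $b\in\mathbb{Z}$ choose an idele $\bb$ of degree $b$, and let
\[
   E_b(h)=\#\{\ww\in F^j:\ \ww h\in\bb\OO^j\}.
\]
The choice of $\bb$ is immaterial, as divisors of degree zero are principal.
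The quantity announced in the introduction is
\[
   T_j(\alpha,b)=\int_{[G]}\sum_{\uu\ne0}|f_\alpha(\uu,h)|^2\,\big(E_b(h)-1\big)\,dh .
\]

\begin{lem}\label{lem:elementary}
\emph{(a)} $|\QQ_j(\alpha,\beta;\cc)-\langle\alpha,\beta\rangle|^2\le
T_j(\alpha,\deg\cc)\,T_j(\beta,\deg\cc)$.

\emph{(b)} For $b\le b'$ one has $E_{b'}-1\le q^{b-b'}(E_b-1)$ and
$E_b\le q^{j(b'-b)}E_{b'}$.
\end{lem}

\begin{proof}
(a) The terms with $\uu=\uu'$ give \eqref{eq:isometry}. For each $\uu$ there
are at most $E_{\deg\cc}(h)-1$ other admissible $\uu'$, and vice versa. Apply
the Cauchy--Schwarz inequality.

(b) The adele $h$ defines a vector bundle on the projective line, which splits
as $\bigoplus\mathcal{O}(a_i)$, and $\log_qE_b(h)=\sum_i\max(0,a_i-b+1)$. When
$b$ is lowered by one, this sum increases by at most $j$. It increases by at
least one if it was positive.
\end{proof}

\subsection{The spectral expansion}

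Let $K_1(\cc)=\{k\in K:\ \ee k\equiv\ee\bmod\cc\}$. We use the following
standard facts.
\begin{itemize}
\item[(i)] $L^2([G])$ is a direct integral of representations induced from the
discrete spectra of Levi subgroups. The components of a function of compact
support are its pairings with the corresponding Eisenstein series \cite{MW2}.
Only the representations in $\mathcal{G}_j$ have non-zero Whittaker
coefficients \cite{MW1}. These are irreducible \cite{Be}, and their Whittaker
functional is unique up to a scalar \cite{Sha}.
\item[(ii)] On the Whittaker model of a generic unitary representation of
$G(F_v)$, the integral of $|W|^2$ over $V(F_v)\backslash P(F_v)$ is an
invariant norm \cite{Be}.
\item[(iii)] For an unramified additive character, the normalized newvector
has the values $\delta^{1/2}(\varpi^{\lambda_v})s_{\lambda_v}(X_v(\pi))$ at
$\varpi^{\lambda_v}$ when $\lambda_{v,j}=0$ \cite{JPSS,Mat}. If $\pi_v$ is
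unramified this holds for every partition $\lambda_v$ \cite{Shi}.
\end{itemize}

\begin{prop}\label{prop:spectral}
For every $j$ and $\cc$ there is a finite positive measure $\mu_\cc$, on the
set of $\pi\in\mathcal{G}_j$ with conductor dividing $\cc$, that has the
following properties.

\emph{(a)} If $\alpha,\beta$ do not involve the places of $\cc$, then
$\QQ_j(\alpha,\beta;\cc)=\int\alpha(\pi)\overline{\beta(\pi)}\,d\mu_\cc(\pi)$.

\emph{(b)} If $\alpha$ involves only terms with $\lambda_{v,j}=0$ for
$v\mid\cc$, and $S\supset\supp\cc$, then
\[
   \QQ_j(\alpha;\cc)\le C^{\#S}\int\|\alpha\|_{S,\pi}^2\,d\mu_\cc(\pi),
   \qquad C=C(j).
\]

\emph{(c)} For $j=r$ and $\cc=Q$, the cuspidal part of $\mu_Q$ is proportional
to the measure that defines $\E_Q$.
\end{prop}

\begin{proof}
For $\alpha$ as in (b) consider the Poincar\'e series
\[
   P_\alpha(h)=\sum_{\uu h\equiv\ee\bmod\cc}f_\alpha(\uu,h),
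\]
which is right invariant under $K_1(\cc)$. Only primitive classes modulo $\cc$
occur in $\QQ_j$, and $K$ permutes them transitively. Hence
$\QQ_j(\alpha,\beta;\cc)=[K:K_1(\cc)]\,\langle P_\alpha,P_\beta\rangle_{L^2}$.

Let $\phi$ be a $K_1(\cc)$-invariant cusp form or Eisenstein series, with
Whittaker function $W_\phi$. Put
$w_\lambda(\phi)=\delta^{-1/2}(\varpi^\lambda)\overline{W_\phi(\mathbf{t}\varpi^\lambda)}$.
Unfolding gives
\[
   \langle P_\alpha,\phi\rangle=C_\cc\sum_\lambda\alpha_\lambda\,w_\lambda(\phi),
\]
with $C_\cc$ independent of $\alpha$ and $\phi$. So only the generic spectrum
contributes. Label a component by the representation $\pi$ to which
$\bar\phi$ belongs, and let $\mu_\cc$ be $[K:K_1(\cc)]$ times the spectral
measure of $P_1$. By (iii),
\[
   w_\lambda(\phi)=w_{\lambda_\cc}(\phi)\prod_{v\nmid\cc}s_{\lambda_v}(X_v(\pi)),
\]
where $\lambda_\cc$ is the part of $\lambda$ at the places of $\cc$. This
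proves (a). It also proves (c): a cuspidal $\pi$ in the support of $\mu_Q$ has
conductor exactly $Q$, so its $K_1(Q)$-invariant vector is the newform, and
the twists arise from the Fourier decomposition under the central element $a$.

For (b) fix $\pi$. By (ii) there is a number $\sigma\ge0$ such that
\[
   \sum_{\lambda_\cc}q^{-\deg\lambda_\cc}|w_{\lambda_\cc}(\phi)|^2=\sigma\|\phi\|^2
\]
for all $K_1(\cc)$-invariant $\phi$ in this component, the sum being over
partitions with $\lambda_{v,j}=0$. Since the $X_v(\pi)$ have modulus at most
one, Cauchy's identity gives
\begin{equation}\label{eq:local}
   \sum_{\lambda_v}q_v^{-|\lambda_v|}|s_{\lambda_v}(X_v(\pi))|^2\le2^{j^2}.
\end{equation}
By Cauchy--Schwarz, with \eqref{eq:local} at the places of $S$ outside $\cc$,
\[
   |\langle P_\alpha,\phi\rangle|^2\le
   2^{j^2\#S}\,C_\cc^2\,\sigma\,\|\alpha\|_{S,\pi}^2\|\phi\|^2 .
\]
On the other hand, for the newvector $\phi_0$, (iii) and \eqref{eq:local} give
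\[
   C_\cc^2\,\sigma\|\phi_0\|^2\le2^{j^2\#S}|\langle P_1,\phi_0\rangle|^2 .
\]
Thus the squared norm of the $\pi$-component of $P_\alpha$ is at most
$4^{j^2\#S}\|\alpha\|_{S,\pi}^2$ times that of $P_1$.
\end{proof}

\section{Determination of the averages}\label{sect:averages}

\subsection{The key estimate}

\begin{prop}\label{prop:key}
Let $1\le j\le r$.

\emph{(a)} Let $\alpha\in H_j$ be homogeneous of degree $m$, let $N\ge1$, and
suppose that $m$, $\ell$, $|b|$ and $\deg S_0$ are at most $K_0N$. Then
\[
  T_j(\alpha,b)\ll q^{C\eps N}\,\sz{\alpha}_{S_0}^2
  \Big(q^{m-jb}+\sum_{k=0}^jq^{k(\ell-b)}\Big),
\]
where $C$ depends only on $j$ and $K_0$.

\emph{(b)} For $0\le k\le j$ and every $\cc$, one has
$\mu_\cc\{\pi:k(\pi)=k\}\ll q^{-(k-\eps)\deg\cc}$.
\end{prop}

The proof is given in Sect.\ \ref{sect:key}. From now on $\lesssim$ denotes an
inequality up to a factor $O(q^{C\eps N})$, with $C$ independent of $\eps$.

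\subsection{Proof of Prop.\ \ref{prop:main}}

Let $\alpha=(s_\kappa^{(r)})^\flat$ and $\alpha'=(s_{\kappa'}^{(r)})^\flat$,
with the factor at $Q$ deleted. Put $\ell=\ell(\kappa)$ and
$\ell'=\ell(\kappa')$. The deleted factor is $1+O(q^{-M/2})$ on the unit disc.
So Lem.\ \ref{lem:schur}(b), used as in the proof of Lem.\ \ref{lem:size},
gives
\[
  |s_\kappa(\Theta_\pi)-\alpha(\pi)|\lesssim q^{-N/2},\qquad
  \|s_\kappa^{(r)}-\alpha\|\lesssim q^{-N/2}
\]
for $\pi$ in the family, while $|\alpha(\pi)|\lesssim1$ and
$\|\alpha\|\lesssim1$. We may therefore work with $\alpha$ and $\alpha'$.

Let $b$ be the smaller of $M$ and $\lceil\max(\ell,m/r)\rceil$, and define
$b'$ likewise. By Lem.\ \ref{lem:size}, \eqref{eq:operations} and Prop.\
\ref{prop:key}(a) we have $T_r(\alpha,b)\lesssim1$. Lem.\
\ref{lem:elementary}(b) then gives $T_r(\alpha,M)\lesssim q^{b-N}$, and the
same holds for $\alpha'$. The hypotheses imply $b+b'\le N+m/r+O(1)$. Hence, by
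Lem.\ \ref{lem:elementary}(a) and Prop.\ \ref{prop:spectral}(a),
\begin{equation}\label{eq:fullspectrum}
   \Big|\int\alpha(\pi)\overline{\alpha'(\pi)}\,d\mu_Q(\pi)
   -\langle\alpha,\alpha'\rangle\Big|\lesssim q^{-\frac12(N-m/r)} .
\end{equation}

If $\pi$ is not cuspidal, one of its summands is unramified, because $Q$ is
prime and conductors add. Thus $k(\pi)\ge1$. By Lem.\ \ref{lem:size} and
Prop.\ \ref{prop:key}(b), these $\pi$ contribute
\[
   \lesssim\sum_{k=1}^rq^{k(\ell+\ell')/2-kM}\lesssim q^{-N/2}
\]
to the integral. So \eqref{eq:fullspectrum} holds for the cuspidal part of
$\mu_Q$ alone. Taking $\kappa=\kappa'=\emptyset$ shows that this part has mass
$1+O(q^{-N/2+\eps N})$. Prop.\ \ref{prop:spectral}(c) completes the proof.
\qed

\subsection{Proof of Thm.\ \ref{thm:ratios}}

Let $\Delta$ denote the Vandermonde determinant, and put
$z_>=z_{n+1}\cdots z_{2n}$ and $N_1=N+2n-1$. Since
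$\Det(1-x'\bar\Theta)=\Det(-x'\bar\Theta)\,\Det(1-\Theta/x')$, the function
$z_>^NZ$ is a symmetric polynomial in $z_1,\dots,z_{2n}$. Furthermore
\[
  \Delta(z)\,z_>^N=\pm z_>^{N_1}\,\Omega,\qquad
  \Omega=\Delta(x)\Delta(x')\prod_{i,l}(1-x_ix_l').
\]
Call a monomial $x^\beta x'^{\beta'}$ \emph{sorted} if
$\max\beta_i+\max\beta_i'<N_1$. This means that, after multiplication by
$z_>^{N_1}$, each of the first $n$ exponents of $z$ is smaller than each of
the last $n$. Let
$\mathcal{A}=(n!)^{-2}\sum_{w\in\mathrm{S}_{2n}}\mathrm{sgn}(w)\,w$. An
antisymmetric polynomial is $\mathcal{A}$ of its sorted part. Together with
\eqref{eq:recipe} this gives
\begin{equation}\label{eq:sorted}
  \Delta(z)z_>^N\big(\E_QZ-\mathcal{R}_N\big)=\pm\,\mathcal{A}\Big[z_>^{N_1}
  \big((\Omega\,\E_QZ)_{\mathrm{sorted}}-\Omega\mathcal{D}\big)\Big].
\end{equation}
We estimate the right side on the product of the annuli
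$|\log|z_i||\le i/N$. There, monomials of degree $O(N)$ are bounded.

By Lem.\ \ref{lem:A}, $\Omega\mathcal{D}$ is holomorphic and bounded for
$|x_i|,|x_i'|\le q^{1/4}$. Its unsorted monomials have degree at least $N$ in
$x,x'$, so they contribute $\lesssim q^{-N/4}$.

Now consider the coefficient in $\Omega Z$ of a sorted monomial times
$y^\sigma y'^{\sigma'}$. By the dual Cauchy identity it is a sum of boundedly
many terms
\[
  \pm\,\Big(s_\nu\prod\mathsf{h}_{\sigma_i}\Big)(\Theta)\ \cdot\
  \overline{\Big(s_{\nu'}\prod\mathsf{h}_{\sigma_i'}\Big)(\Theta)},
\]
where $\nu,\nu'$ have at most $n$ columns, $\ell(\nu)\le\max\beta_i$ and
$\ell(\nu')\le\max\beta_i'$. By Pieri's rule this is a sum of polynomially
many terms $\pm s_\kappa\overline{s_{\kappa'}}$, with depths at most $n+n'$
and $\ell(\kappa)+\ell(\kappa')\le N+2n+2n'$. The corresponding coefficient of
$\Omega\mathcal{D}$ is the same sum of inner products
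$\langle s_\kappa^{(r)},s_{\kappa'}^{(r)}\rangle$.

Only terms with $|\kappa|=|\kappa'|=m$ contribute. With
$s=|\sigma|+|\sigma'|$ we have $2m\le nN+s+O(1)$. For $m\le rN$ we apply
Prop.\ \ref{prop:main}. For $m>rN$ both the average and the inner product are
$O(q^{\eps(N+m)})$, by \eqref{eq:cauchy} and Lems.\ \ref{lem:lindelof} and
\ref{lem:size}. The total error from the sorted monomials is therefore
\[
  \lesssim\sum_{s\ge0}q^{-(\eta-C\eps)s}
  \min\big\{1,\ q^{-((2r-n)N-s)/(4r)}\big\}\lesssim q^{-\eta(2r-n)N},
\]
where we used $\eta\le1/(4r)$.

The right side of \eqref{eq:sorted} is holomorphic and antisymmetric, so
$\E_QZ-\mathcal{R}_N$ is holomorphic on the product of the annuli. On the
distinguished boundary the $|z_i|$ differ by $\gg1/N$, so
$|\Delta(z)|\gg N^{-n(2n-1)}$ there. The maximum principle finishes the proof.
\qed

\subsection{Proof of Thm.\ \ref{thm:zeros}}

For $\ell(\lambda)+\ell(\mu)\le N$ let $\chi_{\lambda\mu}$ be the irreducible
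character of $\U_N$ with highest weight
$(\lambda_1,\lambda_2,\dots,-\mu_2,-\mu_1)$. Koike's formula \cite{Ko} states
that
\[
  \chi_{\lambda\mu}(\Theta)=\sum_\zeta(-1)^{|\zeta|}\,s_{\lambda/\zeta}(\Theta)\,
  \overline{s_{\mu/\zeta^T}(\Theta)} .
\]
Fix $d$ and $\theta>0$. Call $(\lambda,\mu)$ \emph{admissible} if in addition
both depths are at most $d$ and $|\lambda|=|\mu|\le(1-\theta)rN$. For such
pairs, Prop.\ \ref{prop:main} and Lem.\ \ref{lem:schur}(a) give
\begin{equation}\label{eq:character}
  \E_Q\,\chi_{\lambda\mu}=A_{\lambda\mu}+O(q^{-\theta N/2+\eps N}),\qquad
  A_{\lambda\mu}=\sum_\zeta(-1)^{|\zeta|}
  \big\langle s_{\lambda/\zeta}^{(r)},s_{\mu/\zeta^T}^{(r)}\big\rangle .
\end{equation}
The numbers $A_{\lambda\mu}$ do not depend on $Q$, and
$A_{\emptyset\emptyset}=1$.

We claim that $A_{\lambda\mu}\ll q^{-(|\lambda|+|\mu|)/8}$. Put
$\Gamma(u)=\prod(1-y_iu)/\prod(1-x_iu)$, and define $\Gamma'$ likewise.
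Cauchy's identity gives
\[
  \frac{\prod L(x_i)}{\prod L(y_i)}=\sum_\kappa s_\kappa[L]\,s_\kappa[\Gamma],
  \qquad
  \sum_\zeta(-1)^{|\zeta|}s_\zeta[\Gamma]\,s_{\zeta^T}[\Gamma']=Y^{-1}.
\]
Therefore
$\sum A_{\lambda\mu}\,s_\lambda[\Gamma]\,s_\mu[\Gamma']=Y^{-1}\mathcal{D}=A$.
As Lem.\ \ref{lem:schur}(b) holds for every $L$, the operation described there
extracts the coefficient of $s_\kappa[\Gamma]$ from any such series. Apply it
in both sets of variables, on circles of radii $q^{1/8}$ and $q^{1/4}$. The
claim follows from Lem.\ \ref{lem:A}.

Now let $f=\sum a_{\lambda\mu}\chi_{\lambda\mu}$ be a combination of
admissible characters. There are polynomially many of these, and
$\sum|A_{\lambda\mu}|^2\ll1$. So \eqref{eq:character} and Cauchy--Schwarz give
\begin{equation}\label{eq:transfer}
   |\E_Qf|\ll\|f\|_{L^2(\U_N)} .
\end{equation}

By inclusion--exclusion and Poisson summation, $C_\varphi$ is a linear
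combination of products $\prod_i\mathrm{Tr}\,\Theta^{m_i}$ with at most $n$
factors. Here $\sum m_i=0$, and $\sum|m_i|\le2(1-\theta)rN$ for some
$\theta>0$. By Weyl's character formula, multiplication by
$\mathrm{Tr}\,\Theta^{m_i}$ shifts one entry of the sum of the highest weight
and $(N-1,\dots,1,0)$. The depths of $\lambda$ and $\mu$ count the entries
that lie above $N-1$ and below $0$, so they are at most $n$. Also $|\lambda|$
is the largest partial sum of the highest weight, so it is at most the sum of
the positive $m_i$. Thus $C_\varphi-C_\varphi^\infty$ is a combination of
admissible characters.

Under Haar measure, $C_\varphi\to C_\varphi^\infty$ in every $L^p$ with
$p<\infty$. Indeed, the eigenvalues are determinantal, with a kernel that
tends to the sine kernel and is bounded by the reciprocal of the distance
modulo $N$. So the moments of the integrand of $C_\varphi$ are bounded, its
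mean converges, and its values at distant $\tau$ decorrelate uniformly in $N$.
The first assertion now follows from \eqref{eq:transfer}. Under the stronger
support condition, $|C_\varphi-C_\varphi^\infty|^2$ is also a combination of
admissible characters, and the second assertion follows in the same way. \qed

\subsection{Proof of Cor.\ \ref{cor:sine}}

(a) This is Montgomery's argument \cite{Mo}. Apply the pair correlation to
non-negative Schwartz approximations of $(\sin\pi r\gamma/\pi r\gamma)^2$ with
Fourier support inside $(-r,r)$. The mean multiplicity of a zero is then at
most
\[
   \frac1r+\frac1r\int_{-r}^r\Big(1-\frac{|\alpha|}r\Big)\min(|\alpha|,1)\,d\alpha+o(1)
   =1+\frac1{3r^2}+o(1).
\]

(b) For each $n$ choose a countable dense set of Schwartz functions with
compactly supported Fourier transform. Each of them is covered by Thm.\
\ref{thm:zeros} once $r$ is large. A diagonal argument gives $r_0(M)$ such
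that convergence holds for all of them. Taking among them non-negative
majorants of the unit cube, and using stationarity and H\"older's inequality,
we see that the correlation measures of unit cubes are uniformly bounded.
Hence the correlation measures converge vaguely to those of the sine process,
which determine its law. \qed

\section{Proof of the key estimate}\label{sect:key}

We prove both parts of Prop.\ \ref{prop:key} together, by induction on $j$.
Part (b) in rank $j-1$ bounds $\QQ_{j-1}$. That bound gives (a) in rank $j$,
which in turn gives (b) in rank $j$.

\subsection{From $\GL_j$ to $\GL_{j-1}$}

Let $j\ge2$. For $\beta\in H_{j-1}$ and $b\in\mathbb{Z}$ put
\[
  \tilde T(\beta,b)=\int_{[\GL_{j-1}]}\int_{(F\backslash\A)^{j-1}}
  \Big|\sum_{\uu\ne0}\psi(\uu\xx)f_\beta(\uu,h)\Big|^2
  \Big(E_b\begin{pmatrix}\dd h&\xx\\0&1\end{pmatrix}-1\Big)\,d\xx\,dh .
\]
With the last factor omitted, the integral equals $\|\beta\|^2$, by Parseval's
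identity and \eqref{eq:isometry}.

\begin{lem}\label{lem:descent}
\emph{(a)} For $\alpha\in H_j$, and with $D$ running over the effective
divisors,
\[
   T_j(\alpha,b)=\sum_D\tilde T(\alpha_D,b-\deg D).
\]

\emph{(b)} For $b\ge2$ there are $q^{b-1}-1$ effective divisors $\cc_\xi$ of
degree $b-2$, not necessarily distinct, such that
\[
  \tilde T(\beta,b)=q^{1-b}\Big(T_{j-1}(\beta,b-2)
  +\sum_\xi\big(\QQ_{j-1}(\beta;\cc_\xi)-\|\beta\|^2\big)\Big).
\]
\end{lem}

\begin{proof}
(a) Unfold $T_j$ to the integral of $|f_\alpha(\ee,\cdot)|^2(E_b-1)$ over
$P(F)\backslash G(\A)$. The support of the integrand is the disjoint union,
over the effective divisors $D$, of its parts in $z_DP(\A)K$. Here $z_D$ is a
central idele with divisor $D$. Write
\[
   p=\begin{pmatrix}\dd h&\xx\\0&1\end{pmatrix}.
\]
On each part the measure is a constant multiple of the left Haar measure
$|\det h|^{-1}d\xx\,dh$ of $P(\A)$. We have
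$\delta(\mathrm{diag}(a,1))=\delta(a)|\det a|$, and
$\mathbf{t}=\mathrm{diag}(\dd\mathbf{t}',1)$ with $\mathbf{t}'$ the
corresponding element of $\GL_{j-1}$. So the definition of $W_\alpha$ gives
\[
   W_\alpha(z_Dp)=\mathrm{const}\cdot\psi(\xx_{j-1})\,|\det h|^{1/2}\,W_{\alpha_D}(h).
\]
Summing over
$V(F)\backslash P(F)\simeq V_{j-1}(F)\backslash\GL_{j-1}(F)$, we get
\[
   f_\alpha(\ee,z_Dp)=\mathrm{const}\cdot|\det h|^{1/2}
   \sum_{\uu\ne0}\psi(\uu\xx)f_{\alpha_D}(\uu,h).
\]
Finally $E_b(z_Dp)=E_{b-\deg D}(p)$. This proves (a) up to a constant
depending only on $j$. The same computation without the factor $E_b-1$ must
give $\|\alpha\|^2=\sum\|\alpha_D\|^2$, so the constant is one.

(b) The number $E_b(p)$ counts the pairs $(\ww,c)\in F^{j-1}\times F$ with
\[
   \ww h\in\bb\dd^{-1}\OO^{j-1},\qquad\ww\xx+c\in\bb\OO .
\]
As $b>0$, the only such pair with $\ww=0$ is zero. For fixed $\ww$, Poisson
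summation shows that the number of $c$ is
\[
   q^{1-b}\sum_{\xi\in F\cap\dd\bb^{-1}\OO}\psi(\xi\ww\xx),
\]
a sum of $q^{b-1}$ terms. Integration over $\xx$ now gives
\[
  \tilde T(\beta,b)=q^{1-b}\sum_\xi\int_{[\GL_{j-1}]}
  \sum_{\substack{\ww\ne0\\ \ww h\in\bb\dd^{-1}\OO^{j-1}}}\
  \sum_{\uu'-\uu=\xi\ww}f_\beta(\uu,h)\overline{f_\beta(\uu',h)}\,dh .
\]
The term $\xi=0$ is $T_{j-1}(\beta,b-2)$. For $\xi\ne0$ the idele
$\xi\bb\dd^{-1}$ defines an effective divisor $\cc_\xi$ of degree $b-2$.
Eliminating $\ww$, we are left with the sum over all $\uu\ne\uu'$ such that
$(\uu'-\uu)h\in\cc_\xi\OO^{j-1}$. This is the off-diagonal part of
$\QQ_{j-1}(\beta;\cc_\xi)$.
\end{proof}

\subsection{The mean square over the whole spectrum}

\begin{lem}\label{lem:Q}
Assume Prop.\ \ref{prop:key}(b) in rank $j$. Let $\alpha\in H_j$ be
homogeneous, and suppose that its degree, $\ell$, $\deg S_0$ and $\deg\cc$ are
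all $O(N)$. Then
\[
   \QQ_j(\alpha;\cc)\lesssim\sz{\alpha}_{S_0}^2\sum_{k=0}^jq^{k(\ell-\deg\cc)} .
\]
\end{lem}

\begin{proof}
Split $\alpha$ according to the values $D_v=\lambda_{v,j}$ at the places of
$\cc$. The number of divisors $D$ supported on $\cc$ and of degree $O(N)$ is
$\lesssim1$, by Rankin's trick and \eqref{eq:divisor}. As $\QQ_j$ is positive
semi-definite, it suffices to bound it on each piece.

The piece belonging to $D$ gives the function $f_{\alpha^D}(\uu,hz_D^{-1})$.
After the substitution $h\mapsto hz_D$, the congruence modulo $\cc$ becomes
one modulo $\cc'=\cc-\min(\cc,D)$. So the value of the form on this piece is
$\QQ_j(\alpha^D;\cc')$. Apply Prop.\ \ref{prop:spectral}(b) with
$S=S_0\cup\supp\cc$. By \eqref{eq:divisor}, \eqref{eq:operations} and the
assumption,
\[
  \QQ_j(\alpha^D;\cc')\lesssim\sz{\alpha}_{S_0}^2\,q^{-j\deg D}
  \sum_{k=0}^jq^{k\ell-k\deg\cc'} .
\]
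Since $\deg\cc'\ge\deg\cc-\deg D$ and $k\le j$, the lemma follows.
\end{proof}

\subsection{Proof of Prop.\ \ref{prop:key}(a)}

For $j=1$ the function $W_\alpha$ is supported on ideles of degree $m$, where
$E_b-1\le q^{m-b+1}$. So $T_1(\alpha,b)\le q^{m-b+1}\|\alpha\|^2$, which is
enough.

Let $j\ge2$, and assume both parts of the proposition in rank $j-1$. Normalize
$\sz{\alpha}_{S_0}=1$ and use Lem.\ \ref{lem:descent}(a). Only divisors of
degree $e\le m/j$ occur, and there are $O(q^e)$ of degree $e$. The element
$\alpha_D$ has degree $m-je$, and $\sz{\alpha_D}^2\le q^{-je}$ by
\eqref{eq:operations}.

Suppose first that $b-e\ge2$. By Lem.\ \ref{lem:descent}(b), Lem.\ \ref{lem:Q}
and the induction hypothesis,
\begin{equation}\label{eq:step}
  \tilde T(\alpha_D,b-e)\lesssim q^{-je}
  \Big(q^{m-je-j(b-e)}+\sum_{k=0}^{j-1}q^{k(\ell-b+e)}\Big).
\end{equation}
The sum over all $D$ of degree $e$ is thus
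\[
  \lesssim q^{-(j-1)e}\,q^{m-jb}+\sum_{k=0}^{j-1}q^{-(j-1-k)e}\,q^{k(\ell-b)},
\]
which is within the asserted bound.

Now suppose that $b-e<2$. By Lem.\ \ref{lem:elementary}(b), and by
\eqref{eq:step} with $b-e$ replaced by $2$,
\[
  \tilde T(\alpha_D,b-e)\le q^{j(2-b+e)}\big(\tilde T(\alpha_D,2)+\|\alpha_D\|^2\big)
  \lesssim q^{-jb}\big(q^{m-je}+q^{(j-1)\ell}\big).
\]
The sum over all $D$ of degree $e$ is
$\lesssim q^{-jb}(q^m+q^{e+(j-1)\ell})$. Since $je\le m$, we have
$e+(j-1)\ell\le\max(m,j\ell)$, and this too is within the bound. There are
$O(N)$ values of $e$, so (a) follows. \qed

\subsection{Proof of Prop.\ \ref{prop:key}(b)}

Assume (a) in rank $j$, and put $b=\deg\cc$. There are finitely many $\cc$ of
bounded degree, so we may take $b$ large. We use (a) with $N=\ell=b$.

Let $\kappa=(k^b)$ be the rectangle with $b$ rows and $k$ columns, and let
$\beta=(s_\kappa^{(j)})^\flat$, with the factors at $\cc$ deleted. Its degree
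is $kb\le jb$. By Lem.\ \ref{lem:size} and (a) we have $\|\beta\|\lesssim1$
and $T_j(\beta,b)\lesssim1$. Lem.\ \ref{lem:elementary}(a) and Prop.\
\ref{prop:spectral}(a) therefore give
\begin{equation}\label{eq:chebyshev}
   \int|\beta(\pi)|^2\,d\mu_\cc(\pi)\lesssim1 .
\end{equation}
For $k=0$ this is the assertion. For $k\ge1$ it remains to show that $\beta$
is large wherever $k(\pi)=k$.

Let $L$ be the $L$-function of such a $\pi$ without its factors at $\cc$, and
write $L=L_0\prod(1-\omega_au)^{-1}$ as in Lem.\ \ref{lem:lindelof}. For a
rectangle, $c^\kappa_{\nu\zeta}$ is one if $\zeta$ is the complement of $\nu$
in $\kappa$, and zero otherwise. For this $\zeta$ we have
$s_{\zeta^T}(\omega)=(\omega_1\cdots\omega_k)^b\,s_{\nu^T}(\omega^{-1})$.
Hence \eqref{eq:LR} becomes
\[
  \beta(\pi)=\pm(\omega_1\cdots\omega_k)^b\sum_{\nu\subset\kappa}
  (-1)^{|\nu|}\,s_\nu[L_0]\;s_{\nu^T}(\omega_1^{-1},\dots,\omega_k^{-1}).
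\]
Extended over all $\nu$ with at most $k$ columns, the sum equals
$\prod_aL_0(1/\omega_a)$, by the dual Cauchy identity. By Lem.\
\ref{lem:lindelof} this product is $\gg q^{-\eps b}$ in modulus. The added
terms have $|\nu|>b$. By \eqref{eq:cauchy} and $|\omega_a|=q^{1/2}$ they total
$O(q^{-b/3})$. So $|\beta(\pi)|^2\gg q^{kb-2\eps b}$ for large $b$, and
\eqref{eq:chebyshev} gives (b).

This closes the induction and proves Prop.\ \ref{prop:key}, on which Thms.\
\ref{thm:ratios} and \ref{thm:zeros} depended. \qed

\begin{thebibliography}{99}

\bibitem{BDPW} J.\ Bergstr\"om, A.\ Diaconu, D.\ Petersen, C.\ Westerland,
\emph{Hyperelliptic curves, the scanning map, and moments of families of
quadratic $L$-functions}, arXiv:2302.07664.

\bibitem{Be} J.\ Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and
the classification of unitary representations of $\GL(N)$ (non-archimedean
case)}, Lecture Notes in Math.\ 1041, Springer, 1984.

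\bibitem{Bl} V.\ Blomer, \emph{Density theorems for $\GL(n)$}, Invent.\ Math.\
232 (2023).

\bibitem{BG} D.\ Bump, A.\ Gamburd, \emph{On the averages of characteristic
polynomials from classical groups}, Comm.\ Math.\ Phys.\ 265 (2006).

\bibitem{CKL} V.\ Chandee, K.\ Klinger-Logan, X.\ Li, \emph{Pair correlation
of zeros of $\Gamma_1(q)$ $L$-functions}, Math.\ Z.\ 302 (2022).

\bibitem{CLe} V.\ Chandee, Y.\ Lee, \emph{$n$-level density of the low-lying
zeros of primitive Dirichlet $L$-functions}, Adv.\ Math.\ 369 (2020).

\bibitem{CLLR} V.\ Chandee, Y.\ Lee, S.-C.\ Liu, M.\ Radziwi\l\l, \emph{Simple
zeros of primitive Dirichlet $L$-functions and the asymptotic large sieve},
Q.\ J.\ Math.\ 65 (2014).

\bibitem{CLi} V.\ Chandee, X.\ Li, \emph{The sixth moment of automorphic
$L$-functions}, Algebra Number Theory 11 (2017).

\bibitem{CFKRS} J.B.\ Conrey, D.W.\ Farmer, J.P.\ Keating, M.O.\ Rubinstein,
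N.C.\ Snaith, \emph{Integral moments of $L$-functions}, Proc.\ London Math.\
Soc.\ 91 (2005).

\bibitem{CFZ1} J.B.\ Conrey, D.W.\ Farmer, M.R.\ Zirnbauer, \emph{Howe pairs,
supersymmetry, and ratios of random characteristic polynomials for the unitary
groups $\U_N$}, arXiv:math-ph/0511024.

\bibitem{CFZ2} J.B.\ Conrey, D.W.\ Farmer, M.R.\ Zirnbauer,
\emph{Autocorrelation of ratios of $L$-functions}, Commun.\ Number Theory
Phys.\ 2 (2008).

\bibitem{CIS} J.B.\ Conrey, H.\ Iwaniec, K.\ Soundararajan, \emph{The sixth
power moment of Dirichlet $L$-functions}, Geom.\ Funct.\ Anal.\ 22 (2012).

\bibitem{DK} W.\ Duke, E.\ Kowalski, \emph{A problem of Linnik for elliptic
curves and mean-value estimates for automorphic representations}, Invent.\
Math.\ 139 (2000).

\bibitem{IL} H.\ Iwaniec, X.\ Li, \emph{The orthogonality of Hecke
eigenvalues}, Compos.\ Math.\ 143 (2007).

\bibitem{JPSS} H.\ Jacquet, I.I.\ Piatetski-Shapiro, J.\ Shalika,
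\emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math.\ Ann.\ 256
(1981).

\bibitem{KS} N.M.\ Katz, P.\ Sarnak, \emph{Random matrices, Frobenius
eigenvalues, and monodromy}, Amer.\ Math.\ Soc., 1999.

\bibitem{Ko} K.\ Koike, \emph{On the decomposition of tensor products of the
representations of the classical groups: by means of the universal
characters}, Adv.\ Math.\ 74 (1989).

\bibitem{La} L.\ Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de
Langlands}, Invent.\ Math.\ 147 (2002).

\bibitem{Mac} I.G.\ Macdonald, \emph{Symmetric functions and Hall
polynomials}, 2nd ed., Oxford Univ.\ Press, 1995.

\bibitem{Mat} N.\ Matringe, \emph{Essential Whittaker functions for $\GL(n)$},
Doc.\ Math.\ 18 (2013).

\bibitem{MPPR} J.\ Miller, P.\ Patzt, D.\ Petersen, O.\ Randal-Williams,
\emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem{MW1} C.\ M\oe glin, J.-L.\ Waldspurger, \emph{Le spectre r\'esiduel
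de $\GL(n)$}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 22 (1989).

\bibitem{MW2} C.\ M\oe glin, J.-L.\ Waldspurger, \emph{Spectral decomposition
and Eisenstein series}, Cambridge Univ.\ Press, 1995.

\bibitem{Mo} H.L.\ Montgomery, \emph{The pair correlation of zeros of the zeta
function}, Proc.\ Sympos.\ Pure Math.\ 24 (1973).

\bibitem{RS} Z.\ Rudnick, P.\ Sarnak, \emph{Zeros of principal $L$-functions
and random matrix theory}, Duke Math.\ J.\ 81 (1996).

\bibitem{Sa} W.\ Sawin, \emph{A representation theory approach to integral
moments of $L$-functions over function fields}, arXiv:1810.01303.

\bibitem{Sha} J.\ Shalika, \emph{The multiplicity one theorem for $\GL_n$},
Ann.\ of Math.\ 100 (1974).

\bibitem{Shi} T.\ Shintani, \emph{On an explicit formula for class-1
``Whittaker functions'' on $\GL_n$ over $P$-adic fields}, Proc.\ Japan Acad.\
52 (1976).

\bibitem{TZ} J.\ Thorner, A.\ Zaman, \emph{An unconditional $\GL_n$ large
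sieve}, Adv.\ Math.\ 378 (2021).

\bibitem{Wa} V.Y.\ Wang, \emph{Notes on zeta ratio stabilization},
arXiv:2402.01214.

\end{thebibliography}

\end{document}
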